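\documentclass[twoside,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mtheorem*}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{hypo}[thm]{Hypothesis}
\newenvironment{prf}{{\sc Proof.}}{\hfill $\Box$\medskip}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\IBr}{\operatorname{IBr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title[Local determination of character values]{Local determination of
character values at elements with one fixed point}
\author{Claude}
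\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a finite group $G$ act transitively with point stabilizer~$H$, and suppose
that its Sylow $\ell$-subgroups induce abelian groups of exponent~$\ell^a$.
We show that on the elements whose $\ell$-part has one fixed point and
otherwise only cycles of length~$\ell^a$, the non-zero rows of the character
tables of $G$ and~$H$ coincide up to order and signs. The classification of the
finite simple groups is not used.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group and $\ell$ a prime. Alperin's weight conjecture
\cite{Al87} expresses the number of irreducible Brauer characters in an
$\ell$-block of~$G$ through the normalizers of $\ell$-subgroups. After the
reduction theorems of Navarro and Tiep \cite{NT} and of Sp\"ath \cite{Sp}, it
was attacked one family of simple groups at a time. The treatment of $F_4(q)$ by
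An, Hiss and L\"ubeck \cite{AHL} shows what this entails at a bad prime. A
recent preprint of OpenAI \cite{OAI} proves the numerical blockwise conjecture
for all finite groups by a different route, using covers of curves of genus one.

Behind the counting conjectures lies a larger question, which Alperin
\cite{Al76} called the main problem of block theory: to find rules that give
the \emph{values} of the irreducible characters in terms of local subgroups.
Such rules are provided in special situations by the theory of blocks with
cyclic defect groups \cite{Da} and by the theory of exceptional characters; see,
e.g.\ Sibley \cite{Si}. For blocks with abelian defect groups they are predicted
by Brou\'e's conjecture on isotypies \cite{Br}. The picky and subnormalizer
conjectures of Moret\'o and Rizo, for which we refer to \cite{Mo} and \cite{Ma},
propose a rule at a single $\ell$-element~$x$. In its strong form, it says that
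the non-zero character values of~$G$ at~$x$ are, up to signs, those of the
subnormalizer of~$x$.

We prove a rule of this kind. It is most easily stated for a group action, which
need not be faithful. The $\ell$-part of $g\in G$ is written as~$g_\ell$.

\begin{mtheorem*}
Let $G$ act transitively on a finite set~$\Omega$ with point stabilizer~$H$, and
let $a\geq1$. Suppose that the permutation group induced on~$\Omega$ has abelian
Sylow $\ell$-subgroups of exponent dividing~$\ell^a$. Let $\cS$ be the set of
those $g\in G$ for which $g_\ell$ has exactly one fixed point, all its other
cycles having length~$\ell^a$.

Then there is a bijection $\chi\mapsto\chi^*$ between the irreducible characters
of~$G$ and of~$H$ that do not vanish identically on $\cS\cap H$, and there are
signs $\varepsilon_\chi$, such that the following hold.

{\rm (a)} $\chi(h)=\varepsilon_\chi\chi^*(h)$ for all $h\in\cS\cap H$.

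{\rm (b)} $\chi(1)_\ell=\chi^*(1)_\ell$ and
$\chi(1)_{\ell'}\equiv\varepsilon_\chi\chi^*(1)_{\ell'}\pmod\ell$.

{\rm (c)} The $\ell$-block of~$\chi^*$ induces the $\ell$-block of~$\chi$.
\end{mtheorem*}

One bijection and one sign per character serve for all of $\cS$, including its
elements of mixed order. The kernel of the action is arbitrary, so the blocks
involved may have non-abelian defect groups and characters of positive height.
Part~(b) is a congruence of the type introduced by Isaacs and Navarro \cite{IN}.
Among the consequences is the strong subnormalizer conjecture for groups with
elementary abelian Sylow subgroups; see Corollary~\ref{Sub}.

The theorem falls short of a solution of Alperin's problem, even for abelian
Sylow subgroups. It yields neither Brou\'e's conjecture nor the refinements of
Dade's conjecture. The commutativity assumption cannot be omitted
(Remark~\ref{Limits}). We expect the condition on the cycle lengths to be
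unnecessary, but have not been able to remove it.

The proof owes its plan to \cite{OAI}. From there we take the passage to
$\ell$-adic limits of numbers of tuples, the use of independent differentials to
exploit a short Galois orbit of covers, and the appeal to connectedness of a
special fibre. No theorem of \cite{OAI} is used. Congruences for such numbers
were obtained geometrically by Chen \cite{Ch}, and our bad points are related to
the tails studied by Raynaud \cite{Ra}. To pass from numbers of characters to
their values we use curves of every genus $g\geq2$, with $n$ branch points, and
let $2g-2+n$ tend to zero $\ell$-adically. This requires two further tools.
One is a relation between divisors in the spirit of Franchetta's conjecture.
The other attaches normal subgroups of inertia groups to derivations. It is an
algebraic variant of the decomposition of $\ell$-adic differential equations by
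radii of convergence, which goes back to Dwork and Robba; see
\cite[Chapter~12]{Ke}.

Section~2 fixes notation and contains the lemmas on blocks and on divisors.
Section~3 treats derivations and inertia groups. These results are combined in
Section~4 to a divisibility theorem for generating tuples, from which the main
theorem is deduced in Section~5. Section~6 gives applications and discusses the
hypotheses.

\section{Notation and preliminaries}

\subsection{Characters and modular systems}
Throughout, $\cO$ is a complete discrete valuation ring with uniformizer~$\pi$,
residue field $k=\overline{\mathbb F}_\ell$ and field of fractions~$\cK$ of
characteristic~$0$. We replace $\cK$ by a finite extension when convenient, and
assume that it contains all roots of unity needed. For standard block theory we
refer to \cite{Li}.

If $\chi\in\Irr(G)$, then $\omega_\chi\colon Z(\cO G)\to\cO$ is its central
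character. The sum of the elements of a conjugacy class $C$ is~$\hat C$. For a
union $\cS$ of classes, $\Irr(G,\cS)$ consists of the $\chi\in\Irr(G)$ not
vanishing identically on~$\cS$. Its subset $\Irr^\times(G,\cS)$ consists of
those $\chi$ for which $\omega_\chi(\hat C)\in\cO^\times$ for some class
$C\subseteq\cS$.

\subsection{Actions}\label{Actions}
Fix $a\geq1$. For a finite $G$-set $\Omega$, not necessarily transitive, let
$G^\Omega$ be the induced permutation group, and define $\cS=\cS(G,\Omega)$ as in
the main theorem. This is a union of $\ell$-sections. Suppose that
$\cS\neq\emptyset$. Then $|\Omega|\equiv1\pmod\ell$, so that every
$\ell$-subgroup has a fixed point. This has the following consequence.
\begin{equation}\label{Fix}
\parbox{0.85\textwidth}{If an $\ell$-subgroup $Q$ contains an element with
exactly one fixed point, then this is the only fixed point of~$Q$, and it is
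fixed by $N_G(Q)$.}
\end{equation}
In particular, each element of $\cS$ fixes exactly one point. If $\Omega$ is
transitive with point stabilizer~$H$, then $C_G(h)\leq C_G(h_\ell)\leq H$ for
$h\in\cS\cap H$, and every class of~$G$ in~$\cS$ meets~$H$ in a single class
of~$H$.

\subsection{Blocks and sections}

\begin{lem}\label{Major}
Let $Z\leq Z(G)$ be such that $G/Z$ has abelian Sylow $\ell$-subgroups, and let
$\cS$ be a union of $\ell$-sections. If $\chi\in\Irr(G,\cS)$ lies over a faithful
character $\lambda\in\Irr(Z)$, then $\chi\in\Irr^\times(G,\cS)$.
\end{lem}
\begin{prf}
There are an $\ell$-element $x\in\cS$ and $\varphi\in\IBr(C)$, where
$C:=C_G(x)$, with $d^x_{\chi\varphi}\neq0$. The block $e$ of $\varphi$ induces the
block of $\chi$, by Brauer's second main theorem. Let $M$ be the group of
elements that centralize $xZ$ and stabilize~$e$. Then $M/C$ is an $\ell$-group.
Hence $e$ is a block of~$M$, with a defect group $D_0$ such that $M=CD_0$. A
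simple $kM$-module over $\varphi$ is induced from the inertia group
of~$\varphi$. As a module of $M/O_\ell(Z)$, it has the abelian defect group
$D_0/O_\ell(Z)$ as a vertex, by Kn\"orr's theorem \cite{Kn}. So $\varphi$ is
$M$-stable. For $c\in M$ we have $x^c=xz$ with $z\in Z$, and now
$d^x_{\chi\varphi}=\lambda(z)d^x_{\chi\varphi}$. Thus $z=1$ and $M=C$.

Let $(D,e_D)$ be a maximal Brauer pair containing
$(\langle x\rangle O_\ell(Z),e)$. As $D/O_\ell(Z)$ is abelian, $D\leq M$, and so
$x\in Z(D)$. Put $N:=N_G(D)$ and $N_0:=DC_G(D)$. The block idempotent $e_D$ of
$kN_0$ has defect group~$D$. Hence $e_D=\Tr_D^{N_0}(y)$ for a linear combination
$y$ of $\ell$-regular elements of $C_G(D)$. The element
$\Tr_D^G(xy)\in Z(kG)$ is supported on~$\cS$, and its image under the Brauer
homomorphism at~$D$ is $\Tr_{N_0}^N(xe_D)$. The reduction of $\omega_\chi$
therefore maps it to $|N_G(D,e_D):N_0|$, which is not zero in~$k$.
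\end{prf}

\subsection{Divisors on a family of marked curves}

\begin{lem}\label{Franchetta}
Let $X$ be a smooth, connected, projective curve of genus $g\geq2$ over~$k$. Let
$n\geq3$, and let $U\subseteq X^n$ be the complement of the diagonals. Suppose
that a divisor on $X\times U$ is disjoint from the $n$ sections $x_0=x_i$. Then
its degree on the generic fibre of $X\times U\to U$ is divisible by $2g-2+n$.
\end{lem}
\begin{prf}
Let $P$ be the subgroup of the N\'eron--Severi group of $X^2$ formed by the
classes of degree~$0$ on the fibres of both projections. It is isomorphic to the
endomorphism group of the Jacobian. By the theorem of the cube, the
N\'eron--Severi group of a power of $X$ is the direct sum of a group
$\mathbb ZF_j$ for each factor, where $F_j$ is the class of a fibre of the $j$th
projection, and of a copy of~$P$ for each pair of factors. The diagonal
$x_i=x_j$ has class $F_i+F_j+\delta$, where $\delta\in P$ is symmetric and of
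infinite order. The restriction of $\delta$ to the diagonal has degree $-2g$.

Write the class of the closure of our divisor in $X^{n+1}$ as
$\sum d_jF_j+\sum\phi_{ij}$. The degree in question is~$d_0$. The restriction
$\rho_i$ of this class to $\{x_0=x_i\}\cong X^n$ is an integral combination of
diagonals. Its component at $\{j,j'\}$ is $\phi_{jj'}$ if $i\neq j,j'$, and its
component at $\{i,j\}$ is $\phi_{ij}+\phi_{0j}$. As $n\geq3$, it follows that
$\phi_{ij}=c_{ij}\delta$ and $\phi_{0j}=b_j\delta$ for $1\leq i\neq j\leq n$, with
integers $c_{ij}$ and $b_j$. These determine the coefficients of the diagonals in
each~$\rho_i$. The coefficients of $F_j$ in $\rho_i$, for $i\neq j$, and in
$\rho_j$ now give
\[
d_j=b_j+\sum_{i\neq j}c_{ij},\qquad
d_j+d_0-2gb_j=\sum_{i\neq j}(c_{ij}+b_i),
\]
where the sums run over $1\leq i\leq n$. Hence $d_0=(2g-2)b_j+\sum_ib_i$ for
every~$j$. As $g\geq2$, all $b_j$ are equal, and $d_0=(2g-2+n)b_1$.
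\end{prf}

\section{Derivations and inertia groups}

\subsection{A Fitting decomposition}

\begin{lem}\label{Fitting}
Let $(A,\mathfrak m)$ be a noetherian henselian local ring which is
$\ell$-adically complete, and let $\partial$ be a derivation of~$A$. Let
$\Lambda$ be a finitely generated $A$-module with an additive map $\nabla$ such
that $\nabla(fv)=f\nabla v+\ell^a\partial(f)v$ for $f\in A$ and $v\in\Lambda$.

Then there is a unique decomposition $\Lambda=\Lambda^0\oplus\Lambda^1$ into
$\nabla$-stable submodules such that $\nabla$ is nilpotent on
$\Lambda^0/\mathfrak m\Lambda^0$ and bijective on
$\Lambda^1/\mathfrak m\Lambda^1$. Moreover, $v\in\Lambda^0$ if and only if
$\nabla^mv\to0$ in the $\mathfrak m$-adic topology.
\end{lem}
\begin{prf}
Since $\ell^s$ divides $\binom{\ell^s}{i}\ell^{ai}$ for $i\geq1$, the map
$\nabla^{\ell^s}$ is $A$-linear on $\Lambda/\ell^s\Lambda$. The $A$-algebra it
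generates is finite, hence a product of local rings. So $\Lambda/\ell^s\Lambda$
is the direct sum of a submodule on which this map is $\mathfrak m$-adically
nilpotent and one on which it is bijective. By Krull's intersection theorem, the
first consists of the $v$ with $\nabla^mv\to0$, and the second is the
intersection of the images of the $\nabla^m$. Thus both are $\nabla$-stable and
unique, and they are compatible as $s$ varies. Pass to the limit. Uniqueness in
the stated form follows with Nakayama's lemma.
\end{prf}

\subsection{The subgroups $Z_y$}
We work in the following situation.

\begin{hypo}\label{Hyp}
{\rm
Let $A$ be a normal domain, flat and essentially of finite type over~$\cO$. Let
$B$ be its normalization in a finite Galois extension of its field of fractions,
whose group $J$ has abelian Sylow $\ell$-subgroups of exponent
dividing~$\ell^a$. Let $\partial$ be an $\cO$-linear derivation of~$A$ such that
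$\partial\mathfrak q\subseteq\mathfrak q$ for every prime $\mathfrak q$ of height
one that contains $\ell$ or ramifies in~$B$. Extend $\partial$ to the field of
fractions of~$B$, where it commutes with~$J$, and put $\nabla:=\ell^a\partial$.
}
\end{hypo}

A \emph{lattice} is a finitely generated $A$-submodule $\Lambda$ of $B[1/\ell]$
with $\Lambda[1/\ell]=B[1/\ell]$. The next lemma is where the assumption on the
Sylow subgroups enters the geometry.

\begin{lem}\label{Lattice}
There is a $\nabla$-stable lattice.
\end{lem}
\begin{prf}
Call a derivation of a discretely valued field \emph{logarithmic} if
$\partial f/f$ is integral for all $f\neq0$. Equivalently, it preserves the
valuation ring and its maximal ideal. This property passes to the strict
henselization. It then passes to tamely ramified extensions, as these are
generated by roots of a uniformizer. So $\partial$ preserves the localization of
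$B$ at every prime of height one not containing~$\ell$. By normality it preserves
$B[1/\ell]$.

Now take a prime of height one of~$B$ containing~$\ell$. Let $E$ be the field of
fractions of the strict henselization there, and let $Q$ be the Sylow
$\ell$-subgroup of the inertia group. By the above, $\partial$ is logarithmic on
the fixed field $E^Q$. By Kummer theory, $E$ has a basis over $E^Q$ consisting of
elements $v$ with $f:=v^{\ell^a}\in E^Q$. Then $\nabla v=(\partial f/f)v$, so the
span of this basis over the valuation ring of $E^Q$ is $\nabla$-stable. Hence the
set $\bigcup_m\nabla^mB$ is bounded in~$E$. There are only finitely many such
primes, and so this set lies in $\ell^{-N}B$ for some~$N$. Its $A$-span is the
lattice required.
\end{prf}

Let $y\in\Spec B$ be of characteristic~$\ell$, let $\mathfrak p$ be its image in
$\Spec A$, and let $I_y\leq J$ be its inertia group. Write $A'$ and $B'$ for the
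$\ell$-adic completions of the strict henselizations at $\mathfrak p$ and~$y$. By
excellence these are normal domains. Their fields of fractions form a Galois
extension with group $I_y$, and $B\otimes_AA'$ is the product of the $|J:I_y|$
conjugates of~$B'$. The derivation $\partial$ extends to $A'$ and to
$B'[1/\ell]$. Lemmas~\ref{Lattice} and~\ref{Fitting} give a decomposition
\[
B'[1/\ell]=B^0\oplus B^1 .
\]
It does not depend on the choice of a $\nabla$-stable $A'$-lattice, and hence is
$I_y$-stable. By the Leibniz rule and the last assertion of Lemma~\ref{Fitting},
$B^0$ is an $A'[1/\ell]$-subalgebra. As it is also a direct summand, it is the
intersection of $B'[1/\ell]$ with an intermediate field. Therefore
\[
B^0=B'[1/\ell]^{Z_y}\quad\text{for a normal subgroup }
Z_y=Z_y(\partial)\unlhd I_y .
\]
Conjugate points give conjugate subgroups. By the uniqueness in
Lemma~\ref{Fitting}, $Z_y(f\partial)=Z_y(\partial)$ for
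$f\in A\setminus\mathfrak p$.

\begin{prop}\label{Z}
Assume {\rm Hypothesis~\ref{Hyp}}, and let $y$ and $\mathfrak p$ be as above.

{\rm (a)} If a $\nabla$-stable lattice $\Lambda$ is free at~$\mathfrak p$, then
$|J:Z_y|$ is the algebraic multiplicity of the eigenvalue~$0$ of $\nabla$ on the
fibre of $\Lambda$ at~$\mathfrak p$.

{\rm (b)} If a point $\eta$ of characteristic $\ell$ specializes to~$y$, then
$Z_y\leq Z_\eta$.

{\rm (c)} The group $Z_y$ is an $\ell$-group.

{\rm (d)} Let $T\in\mathfrak p$ generate a prime ideal not containing~$\ell$,
and let $u$ generate an inertia group above $TA$. Suppose that $\ell^a$ divides
the order of~$u$, that $\partial A\subseteq TA$ and that $\partial T=T$. Then
$Z_y$ is conjugate to the subgroup of order~$\ell$ of $\langle u\rangle$.
\end{prop}
\begin{prf}
(a) The multiplicity is the rank of $(\Lambda\otimes_AA')^0$. Each of the
$|J:I_y|$ factors of $B\otimes_AA'$ contributes $|I_y:Z_y|$ to this rank.

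(b) Let $A''$ and $B''$ be the rings attached to~$\eta$. The specialization gives
a homomorphism $A'\to A''$ such that $B'\otimes_{A'}A''$ is the product of the
$I_y$-conjugates of $B''$. Let $\Lambda$ be a $\nabla$-stable $A'$-lattice in
$B'[1/\ell]$. The map $\nabla$ is linear and bijective on
$\Lambda^1/\ell\Lambda^1$, and it remains so after base change. Hence
$(\Lambda\otimes A'')^0\subseteq\Lambda^0\otimes A''$, on which $Z_y$ acts
trivially. In particular, $Z_y$ fixes the subring $B''[1/\ell]^{Z_\eta}$ of the
factor $B''[1/\ell]$ elementwise. So it stabilizes this factor and lies
in~$Z_\eta$.

(c) By (b) we may assume that $y$ has height one. If $Q$ is the Sylow
$\ell$-subgroup of~$I_y$, then $\partial$ preserves $(B')^Q$, as in the proof of
Lemma~\ref{Lattice}. So $(B')^Q\subseteq B^0$ and $Z_y\leq Q$.

(d) By flatness there is a homomorphism from $A'$ to an algebraically closed
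field $F$ whose restriction to $A$ has kernel~$TA$. Let $e$ be the order of~$u$,
so that $e_\ell=\ell^a$. As $F$ has characteristic~$0$, the algebra
$B'\otimes_{A'}F$ is a product of copies of $F[\tau]/(\tau^e)$, where $\tau$
comes from an $e$th root of~$T$. The stabilizer in $I_y$ of a factor is conjugate
to $\langle u\rangle$. Since $\partial A'\subseteq TA'$, the map $\nabla$ acts
$F$-linearly on this product, and
\[
\nabla\tau^j=(\ell^aj/e)\,\tau^j\qquad(0\leq j<e).
\]
These eigenvalues lie in $\mathbb Z_{(\ell)}$, and they are units exactly when
$\ell\nmid j$.

Let $\Lambda$ be as in the proof of~(b). On $\Lambda^0/T\Lambda^0$, the linear
map $\nabla$ satisfies a monic polynomial over $A'$ whose lower coefficients lie
in the maximal ideal. On $\Lambda^1/T\Lambda^1$ it satisfies a polynomial with
constant term~$1$, as its inverse is integral over~$A'$. So the eigenvalues on
$B^0\otimes F$ are non-units and those on $B^1\otimes F$ are units. It follows
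that $B^0\otimes F$ is spanned by the $\tau^j$ with $\ell\mid j$ in all the
factors. Its dimension shows that $|Z_y|=\ell$. It contains the identity element
of each factor, so $Z_y$ stabilizes each factor.
\end{prf}

\section{A divisibility theorem for generating tuples}

\begin{thm}\label{Div}
Let a finite group $M$ act on a finite set $\Omega$ without a fixed point.
Suppose that $J:=M^\Omega$ has abelian Sylow $\ell$-subgroups of exponent
dividing~$\ell^a$. Let $g\geq2$, $r\geq3$ and $n\geq r$ be integers with
\[
(2g-2+n)_\ell\geq r\ell^r|J|,
\]
and let $C_1,\dots,C_n$ be classes of $M$ contained in $\cS(M,\Omega)$. Then
$\ell^r$ divides the number of tuples $(a_1,b_1,\dots,a_g,b_g,u_1,\dots,u_n)$
generating~$M$ such that $u_i\in C_i$ for all~$i$ and
\begin{equation}\label{Rel}
[a_1,b_1]\cdots[a_g,b_g]\,u_1\cdots u_n=1 .
\end{equation}
\end{thm}

The proof occupies the rest of this section. As $|\Omega|>1$, the image in $J$ of
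$u_i\in C_i$ has order divisible by~$\ell^a$, and its powers of order $\ell$ fix
exactly one point.

\subsection{The Galois action}
Choose a smooth projective curve $X$ of genus~$g$ over~$\cO$, with geometrically
connected fibres, and a base point in $X(\cO)$. Let $U\subseteq X^n$ be the
complement of the diagonals, let $K$ be its function field, and let
$x_1,\dots,x_n\in X(U)$ be the projections. The special fibre $U_k$ defines a
discrete valuation of~$K$, with residue field $K_0=k(U_k)$. Extend it to an
algebraic closure of~$K$, and let $\Gamma$ be the decomposition group.

The geometric fundamental group of $X_K\setminus\{x_1,\dots,x_n\}$ has the
profinite presentation~(\ref{Rel}), where $u_i$ generates an inertia group
at~$x_i$; see \cite[XIII, 2.12]{SGA}. The absolute Galois group of $K$ acts on it
by means of the base point. It sends $u_i$ to a conjugate of the power given by
the cyclotomic character. As $\cK$ contains the $|M|$th roots of unity, it
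permutes the tuples to be counted, regarded as homomorphisms onto~$M$.

This action factors through a finite Galois extension of~$K$. By Epp's theorem
\cite{Ep} on the elimination of ramification by a finite extension of constants,
we may enlarge $\cO$ so that $\pi$ remains a uniformizer in this extension.

Fix a tuple, and let $L$ be the fixed field of its stabilizer in the absolute
Galois group. Let $R$ be the valuation ring of~$L$ and $L_0=R/\pi R$ its residue
field. The $\Gamma$-orbit of the tuple has length $[L_0:K_0]$. Write
$[L_0:K_0]_\ell=\ell^h$. It suffices to show that $h\geq r$, so we assume from now
on that $h<r$. In particular, $h<n$.

Our homomorphism extends to the arithmetic fundamental group over~$L$. Its
composite with $M\to J$ defines a geometrically connected Galois cover
$Y\to X_L$ with group~$J$, unramified outside the~$x_i$. Let $S$ be the
normalization of~$U$ in~$L$. It is finite over~$U$, and $R$ is its local ring at
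a point~$s$. Let $\cY$ be the normalization of $X_S:=X\times_\cO S$ in the
function field of~$Y$. The fibre of $X_S$ over $s$ is $X_{L_0}$.

\subsection{Good and bad points}
A point $y\in\cY$ of characteristic~$\ell$ is called \emph{good} if $I_y$ has a
fixed point on~$\Omega$, and \emph{bad} otherwise. This depends only on the image
of~$y$ in $X_S$, for which we use the same words. Inertia groups grow under
specialization, so that every specialization of a bad point is bad.

\begin{lem}\label{Sections}
No section $x_i$ of $X_S\to S$ passes through a bad point. If $\eta$ is a generic
point of the fibre $\cY_s$, then $I_\eta$ has exactly one fixed point.
\end{lem}
\begin{prf}
Let $y$ lie over a point of characteristic $\ell$ on the section~$x_i$. Take an
affine neighbourhood $\Spec A$ of that point which meets no other section, and
on which $x_i$ has an equation $T$ such that $dT$ generates the differentials of
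$X_S$ over~$S$. Put $\partial:=T\,\partial/\partial T$. A prime of height one
of~$A$ that does not dominate $S$ has a uniformizer coming from~$S$, which is
killed by~$\partial$. Among the other primes of height one, none contains $\ell$
and only $TA$ ramifies. So Hypothesis~\ref{Hyp} holds.

By Proposition~\ref{Z}(d), the normal subgroup $Z_y$ of $I_y$ has exactly one
fixed point. Hence $y$ is good. Each $\eta$ specializes to such a point~$y$. The
second claim thus follows from Proposition~\ref{Z}(b),(c) and~(\ref{Fix}).
\end{prf}

\begin{lem}\label{Exist}
The curve $X_{L_0}$ has a bad closed point.
\end{lem}
\begin{prf}
Assign to each irreducible component of $\cY_s$ the fixed point of the inertia
group of its generic point. This assignment is $J$-equivariant, and two
components meeting at a good point receive the same element of~$\Omega$. The
scheme $\cY\times_S\Spec R$ is normal and proper over~$R$, with geometrically
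connected generic fibre. So $\cY_s$ is connected, by Zariski's connectedness
theorem. If all its closed points were good, the assignment would be constant,
and $J$ would have a fixed point.
\end{prf}

To bound the bad points we differentiate with respect to a branch point.

\begin{lem}\label{Bound}
A bad closed point of $X_{L_0}$ has degree at most $(h+1)|J|$ over~$L_0$.
\end{lem}
\begin{prf}
Let $t$ be an \'etale coordinate of $X$ over $\cO$ at the generic point of~$X_k$,
and put $t_i:=t(x_i)\in R$. The $dt_i$ form a basis of $\Omega^1_{K_0/k}$. The
space $\Omega^1_{L_0/k}$ also has dimension~$n$. Its quotient
$\Omega^1_{L_0/K_0}$ by the span of the $dt_i$ has dimension
$\log_\ell[L_0:K_0L_0^\ell]\leq h$. After renumbering, $dt_1,\dots,dt_{n-h}$ are
therefore linearly independent in $\Omega^1_{L_0/k}$. The finitely generated
$R$-module $\Omega^1_{R/\cO}$ has rank~$n$ and reduces modulo~$\pi$ to
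$\Omega^1_{L_0/k}$, so it is free. Thus $R$ has an $\cO$-linear derivation $w$
with
\[
w(t_1)=1,\qquad w(t_2)=\dots=w(t_{n-h})=0 .
\]

Extend $w$ to $X_R$ by letting it kill the functions on~$X$. It preserves the
ideals of the special fibre and of the sections $x_2,\dots,x_{n-h}$. Let $\Delta$
be the sum of the remaining $h+1$ sections. If $f$ is a local equation
of~$\Delta$, then $fw$ satisfies Hypothesis~\ref{Hyp}. Near the closed point
of~$x_1$ we can take $f=-T$ with $T:=t-t_1$, and then Proposition~\ref{Z}(d)
applies to $fw$. By Proposition~\ref{Z}(b),(c) and~(\ref{Fix}), the group
$Z_\eta(w)$ has exactly one fixed point, for every generic point $\eta$
of~$\cY_s$.

Put $\nabla:=\ell^aw$, and choose a $\nabla$-stable lattice $\Lambda$ over the
local ring of $X_R$ at the generic point of $X_{L_0}$. Let $\mathcal B$ be the
direct image on $X_R$ of the structure sheaf of $\cY\times_S\Spec R$. The
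sections of $\mathcal B[1/\ell]$ that lie in $\Lambda$ form a coherent
sheaf~$\cL$. Its reduction $\bar\cL:=\cL/\pi\cL$ embeds in
$\Lambda/\pi\Lambda$, and so is torsion free on the smooth curve $X_{L_0}$. Hence
$\bar\cL$ and $\cL$ are locally free of rank~$|J|$. The operators $f\nabla$
preserve~$\cL$, so $\nabla$ induces a linear map $\bar\cL\to\bar\cL(\Delta)$. The
coefficients of its characteristic polynomial are sections $c_j$ of
$\cO_{X_{L_0}}(j\Delta)$, where $0\leq j\leq|J|$ and $c_0=1$.

Let $j$ be maximal with $c_j\neq0$. Let $y$ lie over a closed point outside
$\Delta$ at which $c_j$ does not vanish, and let $\eta$ specialize to~$y$. By
Proposition~\ref{Z}(a),(b) we have $Z_y(w)=Z_\eta(w)$. This is a normal subgroup
of~$I_y$ with exactly one fixed point, so $y$ is good. The points on $\Delta$ are
good by Lemma~\ref{Sections}. Thus every bad point lies in the divisor of zeros
of~$c_j$, which has degree $j(h+1)$.
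\end{prf}

\subsection{Proof of Theorem~\ref{Div}}
By Lemmas~\ref{Exist} and~\ref{Bound}, there is a bad closed point of $X_{L_0}$
of degree $m\leq(h+1)|J|$. Its closure in $X_S$ consists of bad points. By
Lemma~\ref{Sections}, this closure meets none of the sections~$x_i$. Push it
forward, as a cycle, along the finite map $X_S\to X_U$. We obtain a divisor on
$X_k\times U_k$, disjoint from the sections, of degree $m[L_0:K_0]$ on the generic
fibre. By Lemma~\ref{Franchetta},
\[
(2g-2+n)_\ell\leq m\ell^h\leq(h+1)\ell^h|J|<r\ell^r|J| .
\]
This contradicts our assumption. So the length of every $\Gamma$-orbit is
divisible by~$\ell^r$.\hfill$\Box$

\section{Proof of the main theorem}

Let $G$, $H$, $\Omega$ and $\cS$ be as in the main theorem. We may assume that
$\cS\neq\emptyset$, and we put $\cS_H:=\cS\cap H$. Assertion~(b) says that
$\chi(1)/\chi^*(1)\in\varepsilon_\chi+\ell\mathbb Z_{(\ell)}$.

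\subsection{Blocks}\label{Blocks}
We first observe that (a) implies~(c). Take $h\in\cS_H$ with $\chi(h)\neq0$, and
put $x:=h_\ell$. Then $C_G(x)=C_H(x)$, and $xs\in\cS_H$ for all $\ell$-regular
$s\in C_G(x)$. So (a) gives
$d^x_{\chi\varphi}=\varepsilon_\chi d^x_{\chi^*\varphi}\neq0$ for some
$\varphi\in\IBr(C_G(x))$. If $e$ is the block of $\varphi$, then $\chi$ lies in
$e^G$ and $\chi^*$ lies in $e^H$, by Brauer's second main theorem. Finally,
$(e^H)^G=e^G$.

\subsection{Passing to the limit}

\begin{prop}\label{Units}
There is a bijection $\Irr^\times(G,\cS)\to\Irr^\times(H,\cS_H)$ with the
properties {\rm (a)}--{\rm (c)} of the main theorem.
\end{prop}
\begin{prf}
For $z\in Z(\cO G)$, let $z'\in Z(\cO H)$ be obtained by deleting the terms
outside~$H$. Let $z_1,\dots,z_n\in Z(\cO G)$ be supported on~$\cS$. Give each
solution of~(\ref{Rel}) in~$G$ the weight $\prod_iz_i(u_i)$, where $z_i(u_i)$ is
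the coefficient of $u_i$ in~$z_i$. By Frobenius' formula, the total weight is
$|G|\,T_G$, where
\[
T_G:=\sum_{\chi\in\Irr(G)}\Bigl(\frac{|G|}{\chi(1)}\Bigr)^{2g-2}
\prod_{i=1}^n\omega_\chi(z_i).
\]
Define $T_H$ in the same way from the $z_i'$. A solution of non-zero weight fixes
at most one point of~$\Omega$, and the solutions fixing a given point have total
weight $|H|\,T_H$. Hence $|G|(T_G-T_H)$ is the total weight of the solutions
generating a subgroup without a fixed point. It is thus an $\cO$-linear
combination of numbers to which Theorem~\ref{Div} applies. For fixed $g\geq2$ we
conclude that
\begin{equation}\label{Limit}
T_G-T_H\longrightarrow0\quad\text{as } s\to\infty,
\text{ where } n=s!-(2g-2),
\end{equation}
in the $\ell$-adic topology and uniformly in the~$z_i$.

Let $C_1,\dots,C_d$ be the classes of $G$ in~$\cS$. As $k$ is infinite, there is
an $\cO$-linear combination $z$ of the $\hat C_j$ such that $\omega_\chi(z)$ and
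$\omega_\psi(z')$ are units for all $\chi\in\Irr^\times(G,\cS)$ and
$\psi\in\Irr^\times(H,\cS_H)$. For all other irreducible characters these values
are non-units. Attach to $\chi\in\Irr^\times(G,\cS)$ the point
\[
P_\chi:=\Bigl(\frac{|G|^2}{\chi(1)^2\,\omega_\chi(z)^2},\
\frac{\omega_\chi(\hat C_1)}{\omega_\chi(z)},\dots,
\frac{\omega_\chi(\hat C_d)}{\omega_\chi(z)}\Bigr)\in\cK^\times\times\cK^d,
\]
and define $P_\psi$ likewise, using $H$, $z'$ and the $\hat C_j'$.

Let $f=X_0^{g-1}X_1^{m_1}\cdots X_d^{m_d}$ be a monomial with $g\geq2$.
In~(\ref{Limit}), take $m_j$ of the $z_i$ equal to $\hat C_j$ for each~$j$, and
all the others equal to~$z$. For $c\in\cO$, the sequence $c^{s!}$ tends to~$1$ if
$c$ is a unit, and to~$0$ otherwise. We obtain
\[
\sum_\chi f(P_\chi)=\sum_\psi f(P_\psi).
\]
This holds for all polynomials divisible by $X_0$, and the first coordinates of
our points are not zero. By interpolation, there is a bijection
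$\chi\mapsto\chi^*$ with $P_\chi=P_{\chi^*}$.

The first coordinate gives a sign $\varepsilon_\chi$ with
\begin{equation}\label{Sign}
\chi(1)\,\omega_\chi(z)/|G|=\varepsilon_\chi\,\chi^*(1)\,\omega_{\chi^*}(z')/|H|.
\end{equation}
Multiplying by the other coordinates, we find
$\chi(h)/|C_G(h)|=\varepsilon_\chi\chi^*(h)/|C_H(h)|$ for $h\in C_j\cap H$. As
$C_G(h)=C_H(h)$, this proves~(a), and hence~(c). By~(c), the units
$\omega_\chi(z)$ and $\omega_{\chi^*}(z')$ are congruent modulo~$\pi$. Since
$|G:H|\equiv1\pmod\ell$, assertion~(b) now follows from~(\ref{Sign}).
\end{prf}

\subsection{Clifford theory}
Let $N$ be the kernel of the action. Call $\theta\in\Irr(N)$ \emph{relevant} if
its stabilizer $H_\theta$ meets~$\cS$. By the Clifford correspondence, every
character in $\Irr(G,\cS)$ or $\Irr(H,\cS_H)$ lies over a relevant character.

If $\theta$ is relevant, then by~(\ref{Fix}) some Sylow $\ell$-subgroup of
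$G_\theta$ has the point stabilized by $H$ as its only fixed point. Suppose that
$\theta^y$ is relevant as well, where $y\in G$. We may choose $y$ so that it
conjugates such a Sylow subgroup for $\theta$ to one for $\theta^y$, and then
$y\in H$. Thus relevant characters that are conjugate in~$G$ are conjugate
in~$H$, and we may work over one relevant $\theta$ at a time. For the same reason,
\begin{equation}\label{Ind}
\Ind_{G_\theta}^G(\chi_0)(h)=
\Ind_{H_\theta}^H\bigl(\Res^{G_\theta}_{H_\theta}(\chi_0)\bigr)(h)
\end{equation}
for every $h\in\cS_H$ and every character $\chi_0$ of $G_\theta$. Indeed, only
the $h$-stable conjugates of~$\theta$ contribute to either side.

There is a central extension $\tilde G$ of $G_\theta$ by a finite cyclic
group~$Z$, containing a normal copy of~$N$, such that $\theta$ extends to a
character $\tilde\theta$ of~$\tilde G$ lying over a faithful character
$\lambda^{-1}\in\Irr(Z)$; see \cite[Chapter~5]{Na}. Let $\tilde H$ be the inverse
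image of $H_\theta$, and put $G_1:=\tilde G/N$ and $H_1:=\tilde H/N$. The maps
\[
\zeta\mapsto\Ind_{G_\theta}^G(\tilde\theta\zeta),\qquad
\xi\mapsto\Ind_{H_\theta}^H(\tilde\theta\xi)
\]
are bijections from the irreducible characters of $G_1$, respectively $H_1$,
over~$\lambda$ to those of $G$, respectively $H$, over~$\theta$.

The group $G_1/Z\cong G_\theta/N$ has abelian Sylow $\ell$-subgroups of exponent
dividing~$\ell^a$. So Proposition~\ref{Units} applies to the action of $G_1$ on
the cosets of $H_1$, which form a $G_\theta$-orbit in~$\Omega$. The corresponding
set $\cS_1$ contains every element of $H_1$ whose image in $H_\theta/N$ comes
from~$\cS$. Also $\cS_1Z=\cS_1$, so the bijection preserves central characters
on~$Z$. By Lemma~\ref{Major}, it restricts to a bijection $\zeta\mapsto\zeta^*$
between all the members of $\Irr(G_1,\cS_1)$ and of $\Irr(H_1,\cS_1\cap H_1)$
that lie over~$\lambda$.

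Let $\chi\in\Irr(G)$ and $\chi^*\in\Irr(H)$ correspond to $\zeta$ and $\zeta^*$.
By~(\ref{Ind}) we have $\chi=\varepsilon_\zeta\chi^*$ on $\cS_H$, and every
character of $G$ or $H$ over $\theta$ that does not arise in this way vanishes
on~$\cS_H$. Moreover,
\[
\frac{\chi(1)}{\chi^*(1)}=\frac{|G:H|}{|G_\theta:H_\theta|}\cdot
\frac{\zeta(1)}{\zeta^*(1)}\in\varepsilon_\zeta+\ell\mathbb Z_{(\ell)},
\]
as both indices are congruent to~$1$ modulo~$\ell$. Discarding the pairs
$(\chi,\chi^*)$ that vanish on $\cS_H$, we obtain a bijection satisfying (a)
and~(b). It satisfies (c) by Subsection~\ref{Blocks}. The main theorem is
proved.\hfill$\Box$

\section{Applications and limitations}

\begin{cor}\label{Sub}
Let $G$ have an abelian Sylow $\ell$-subgroup $P$ of exponent $\ell^a>1$, and let
$N_G(P)\leq H\leq G$. Then the main theorem applies to the action on the cosets
of~$H$, and $\cS$ contains the $\ell$-section of every $x\in P$ of order $\ell^a$
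with $C_G(x^{\ell^{a-1}})\leq H$.

In particular, let $P$ be elementary abelian, $1\neq x\in P$ and
$H=\langle N_G(P),C_G(x)\rangle$. Then there is a bijection between the
irreducible characters of $G$ and of $H$ not vanishing at~$x$ which preserves the
$\ell$-parts of the degrees and, up to signs, the values at~$x$.
\end{cor}
\begin{prf}
Put $z:=x^{\ell^{a-1}}$, and suppose that $z^y\in H$. Then $z^{yh}\in P$ for some
$h\in H$. By Burnside's fusion theorem, $yh\in C_G(z)N_G(P)\subseteq H$. So $z$
fixes only one coset, and $x\in\cS$.
\end{prf}

For abelian $P$, the group $\langle N_G(P),C_G(x)\rangle$ is the subnormalizer
of~$x$; see \cite{Ma}. The last assertion is therefore the strong subnormalizer
conjecture for these groups.

\begin{rem}
{\rm
The subgroup $H$ need not be $\ell$-local. Let $G=F_4(q)$, let $\ell\geq5$, and
suppose that $(q-1)_\ell=\ell^a>1$. Then $P$ lies in a split maximal torus.
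Let $H=\operatorname{Spin}_8^+(q).S_3$ be generated by the normalizer of this
torus and the long root subgroups. If every short root takes a value of
order~$\ell^a$ at $x\in P$, then the centralizer of $x^{\ell^{a-1}}$ is generated
by the torus and long root subgroups. So Corollary~\ref{Sub} matches the
characters of $G$ and $H$ on the sections of all these elements at once.
}
\end{rem}

\begin{rem}\label{Limits}
{\rm
The main theorem becomes false if the word ``abelian'' is deleted. Let
$G=\operatorname{PSU}_3(3)$ act on $28$ points, with $\ell=3$ and $a=1$. A Sylow
$3$-subgroup is extraspecial of exponent~$3$ and acts regularly on $27$ points.
At a generator of its centre, the character of $G$ of degree~$14$ has value~$5$;
see \cite{At}. The irreducible characters of $H=3^{1+2}_+{:}8$ only take the
values $1$, $8$ and $-3$ there.

The condition on the cycle lengths is used through Proposition~\ref{Z}(d).
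Without it we cannot keep the bad points away from the branch points, and
Lemma~\ref{Franchetta} is no longer applicable.
}
\end{rem}

\begin{thebibliography}{99}

\bibitem{Al76} J.~L. Alperin, The main problem of block theory, in:
\emph{Proceedings of the Conference on Finite Groups (Park City, 1975)},
Academic Press, 1976, 341--356.

\bibitem{Al87} J.~L. Alperin, Weights for finite groups, \emph{Proc. Sympos.
Pure Math.} 47, Part~1 (1987), 369--379.

\bibitem{AHL} J. An, G. Hiss and F. L\"ubeck, The inductive blockwise Alperin
weight condition for the Chevalley groups $F_4(q)$, \emph{Mem. Amer. Math. Soc.}
(2024).

\bibitem{Br} M. Brou\'e, Isom\'etries parfaites, types de blocs, cat\'egories
d\'eriv\'ees, \emph{Ast\'erisque} 181--182 (1990), 61--92.

\bibitem{Ch} W.~Y. Chen, Nonabelian level structures, Nielsen equivalence, and
Markoff triples, \emph{Ann. of Math.} 199 (2024), 301--443.

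\bibitem{At} J.~H. Conway, R.~T. Curtis, S.~P. Norton, R.~A. Parker and
R.~A. Wilson, \emph{Atlas of Finite Groups}, Clarendon Press, 1985.

\bibitem{Da} E.~C. Dade, Blocks with cyclic defect groups, \emph{Ann. of Math.}
84 (1966), 20--48.

\bibitem{Ep} H.~P. Epp, Eliminating wild ramification, \emph{Invent. Math.} 19
(1973), 235--249; see also The Stacks Project, Tag 09F9.

\bibitem{SGA} A. Grothendieck, \emph{Rev\^etements \'etales et groupe
fondamental (SGA~1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{IN} I.~M. Isaacs and G. Navarro, New refinements of the McKay
conjecture for arbitrary finite groups, \emph{Ann. of Math.} 156 (2002),
333--344.

\bibitem{Ke} K.~S. Kedlaya, \emph{$p$-adic Differential Equations}, Cambridge
University Press, 2010.

\bibitem{Kn} R. Kn\"orr, On the vertices of irreducible modules, \emph{Ann. of
Math.} 110 (1979), 487--499.

\bibitem{Li} M. Linckelmann, \emph{The Block Theory of Finite Group Algebras},
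Vols. I, II, Cambridge University Press, 2018.

\bibitem{Ma} G. Malle, Picky elements, subnormalisers, and character
correspondences, \emph{Forum Math. Sigma} (2025).

\bibitem{Mo} A. Moret\'o, Alperin's main problem of block theory,
arXiv:2605.11988.

\bibitem{Na} G. Navarro, \emph{Character Theory and the McKay Conjecture},
Cambridge University Press, 2018.

\bibitem{NT} G. Navarro and P.~H. Tiep, A reduction theorem for the Alperin
weight conjecture, \emph{Invent. Math.} 184 (2011), 529--565.

\bibitem{OAI} OpenAI, The blockwise Alperin weight conjecture, preprint,
September 23, 2026, \texttt{github.com/openai/math}.

\bibitem{Ra} M. Raynaud, Sp\'ecialisation des rev\^etements en caract\'eristique
$p>0$, \emph{Ann. Sci. \'Ecole Norm. Sup.} 32 (1999), 87--126.

\bibitem{Si} D.~A. Sibley, Coherence in finite groups containing a Frobenius
section, \emph{Illinois J. Math.} 20 (1976), 434--442.

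\bibitem{Sp} B. Sp\"ath, A reduction theorem for the blockwise Alperin weight
conjecture, \emph{J. Group Theory} 16 (2013), 159--220.

\end{thebibliography}

\end{document}
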